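\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}

\title{Asymptotic structure and existence of large steady Navier--Stokes flows around a rotating body in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the behavior at infinity of every steady Navier--Stokes flow around a rotating two-dimensional body that grows sublinearly or has a finite Dirichlet integral. Neither the flow nor the data are assumed small, and the flux through the boundary is arbitrary. After a shift of the center, the flow is asymptotic to a Hamel flow. For zero flux the profile is the circular flow whose strength is given by the torque, and the vorticity decays exponentially if the force has bounded support. We also show that Leray's construction yields a flow decaying like $|x|^{-1}$, for a body of any shape and every nonzero angular velocity. The main tool is a weighted estimate of the vorticity in coordinates adapted to the streamlines of the relative velocity.
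\end{abstract}

\section{Introduction and the main results}

Let a rigid body occupy a bounded simply connected domain $\mathcal B\subset\R^2$ with $C^2$-boundary, and let a viscous incompressible fluid fill $\Omega:=\R^2\setminus\overline{\mathcal B}$. For a body at rest, Leray \cite{L} constructed steady flows with finite Dirichlet integral by solving the problem in larger and larger discs. In the plane this integral does not control the velocity at infinity, and the Stokes paradox rules out the obvious linearization. Unforced flows in Leray's class are known to have a limit at infinity \cite{GW,KPR}, and his construction attains the prescribed limit if that limit is small and nonzero \cite{KR}. For large data the problem is open; see \cite{KZ} for a recent account.

We study a body that rotates with constant angular velocity $a\neq0$. A flow that is steady in the frame of the body satisfies
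\begin{equation}\label{NS}
-\Delta u-a(x^\perp\cdot\nabla u-u^\perp)+\nabla p+u\cdot\nabla u=f,\qquad \Div u=0\qquad\text{in }\Omega,
\end{equation}
where $x^\perp:=(-x_2,x_1)^\top$. By a \emph{solution} we mean a pair $\{u,p\}\in H^1_{loc}(\overline\Omega)\times L^2_{loc}(\overline\Omega)$ satisfying \eqref{NS} in the sense of distributions. No boundary condition is imposed unless we say so. With $A_R:=\{R<|x|<2R\}$, our assumption on the force is
\begin{equation}\label{force}
f\in L^2_{loc}(\overline\Omega),\qquad \|f\|_{L^2(A_R)}=O(R^{-2-\delta})\quad\text{as }R\to\infty,
\end{equation}
for some $\delta>0$. The decay condition holds if $f(x)=O(|x|^{-3-\delta})$. Let $\nu$ be the unit normal pointing out of $\Omega$, and let $T(u,p):=\nabla u+(\nabla u)^\top-pI$. The normalized flux and the total torque are
\begin{align}
k&:=-\frac1{2\pi}\int_{\partial\Omega}\nu\cdot u\,d\sigma,\label{flux}\\
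M&:=\int_{\partial\Omega}y^\perp\cdot\big\{\big(T(u,p)+au\otimes y^\perp-u\otimes u\big)\nu\big\}\,d\sigma+\int_\Omega y^\perp\cdot f\,dy.\label{torque}
\end{align}
The boundary integral in \eqref{torque} is the pairing of $H^{1/2}(\partial\Omega)$ with a normal trace.

Hishida \cite{Hi} discovered that rotation resolves the Stokes paradox. Every solution of the linearized system with $u=o(|x|)$ is, up to $o(|x|^{-1})$, the sum of a constant vector, a flux carrier and a multiple of $x^\perp/|x|^2$. The nonlinear results known to us are all perturbative. Higaki, Maekawa and Nakahara \cite{HMN} constructed a flow with the circular profile, under the no-slip condition $u|_{\partial\Omega}=ax^\perp$, when $a$ and $f$ are small. Gallagher, Higaki and Maekawa \cite{GHM} allowed any $a\ne0$ when the body is a disc, by perturbing the explicit solution available in that case. Hishida and Kyed \cite[Theorem 1.1]{HK} considered a given solution with $k=0$ and $u=O(|x|^{-1})$, and proved
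\begin{equation}\label{HKexp}
u(x)=M\frac{x^\perp}{4\pi|x|^2}+O(|x|^{-1-\delta})
\end{equation}
for $\delta\in(0,1/2)$. They require four quantities to be small in a way that depends on $a$: the suprema of $|x||u|$ and $|x|^{3+\delta}|f|$, the torque, and a local norm of $\{u,p\}$. The corresponding three-dimensional result for Leray solutions \cite{FGK} also needs smallness.

We remove all four smallness conditions from the theorem of Hishida and Kyed, together with the assumption of decay and the restriction on the flux. Two families of exact solutions show what form the result must take. First, the flows of Hamel \cite{Ha},
\begin{equation}\label{hamel}
U_{k,M,c}(x):=k\frac{x}{|x|^2}+\big(\Gamma_0(|x|)+c|x|^{2+k}\big)\frac{x^\perp}{|x|^2},\qquad
\Gamma_0(r):=\begin{cases}\dfrac{M}{2\pi(2+k)},&k\neq-2,\\[8pt] -\dfrac{M}{2\pi}\log r,&k=-2,\end{cases}
\end{equation}
are invariant under rotations. They therefore solve \eqref{NS} with $f=0$ in $\R^2\setminus\{0\}$ for every $a$. Second, if $\{u,p\}$ solves \eqref{NS} and $u_\infty\in\R^2$, then
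\begin{equation}\label{shift}
\widetilde u(x):=u(x+x_0)-u_\infty,\qquad \widetilde p(x):=p(x+x_0)+au_\infty^\perp\cdot x,\qquad x_0:=-u_\infty^\perp/a,
\end{equation}
solves \eqref{NS} in $\Omega-x_0$ with force $f(\cdot+x_0)$ and the same flux. Indeed, $ax_0^\perp=u_\infty$, so the relative velocity $u-ax^\perp$ is merely translated. Our main theorem says that shifted Hamel flows are the only possible profiles.

\begin{thm}\label{main}
Let $a\in\R\setminus\{0\}$, and let $f$ satisfy \eqref{force} with $\delta\in(0,1)$. Let $\{u,p\}$ be a solution to \eqref{NS} such that
\begin{equation}\label{class}
u(x)=o(|x|)\ \text{ as }|x|\to\infty\qquad\text{or}\qquad\nabla u\in L^2(\Omega).
\end{equation}
Then the mean value of $u$ over the circle $|x|=r$ has a limit $u_\infty\in\R^2$ as $r\to\infty$. Let $M$ be the torque \eqref{torque} of the shifted flow \eqref{shift}. There is $c\in\R$, with $c=0$ if $k\ge0$, such that
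\begin{equation}\label{structure}
u(x)=u_\infty+U_{k,M,c}(x-x_0)+O(|x|^{-1-\delta})\qquad\text{as }|x|\to\infty.
\end{equation}
In the single case $k=-2-\delta$, the remainder is to be multiplied by $\log|x|$. In particular, if $k=0$, then
\begin{equation}\label{structure0}
u(x)=u_\infty+M\frac{x^\perp}{4\pi|x|^2}+O(|x|^{-1-\delta}).
\end{equation}
\end{thm}

If $u\to0$ at infinity, there is no shift, and \eqref{structure0} is \eqref{HKexp}. The theorem is sharp in three respects. The solutions $u=\varepsilon x^\perp$ show that $o(|x|)$ cannot be replaced by $|u|\le\varepsilon|x|$. The flow $u=|x|^{-2-\delta}x^\perp$ with $f=-\Delta u$ shows that the order of the remainder is optimal. The potential flow $u=\nabla(x_1/|x|^2)$ with $f=0$ shows that \eqref{structure0} fails for $\delta>1$. For zero flux, however, the expansion can be continued. We write $z=x_1+ix_2$.

\begin{thm}\label{higher}
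Let $a\ne0$, and let $\{u,p\}$ be a solution to \eqref{NS} with \eqref{class} and $k=0$.
\begin{enumerate}
\item[(i)] If \eqref{force} holds with a non-integer $\delta>0$, then there are $c_j\in\mathbb C$ such that
\[
u_1-iu_2=\sum_{0\le j<1+\delta}c_jz^{-j}+O(|x|^{-1-\delta}).
\]
\item[(ii)] If $f\in L^2(\Omega)$ has bounded support, then $\omega:=\curl u$ satisfies
\[
|\omega(x)|+|\nabla\omega(x)|=O(e^{-\lambda|x|})\qquad\text{for every }\lambda<\sqrt{|a|/2}.
\]
\end{enumerate}
\end{thm}

The number $\sqrt{|a|/2}$ is the exact decay rate of $K_1(\sqrt{-ia}\,r)e^{i\theta}$, which solves the linearized vorticity equation. Since Theorem \ref{main} covers Leray's class, it also leads to existence for large data.

\begin{thm}\label{exist}
Let $a\neq0$, let $f$ satisfy \eqref{force} with $\delta\in(0,1)$, and let $u_*\in H^{1/2}(\partial\Omega)^2$ satisfy $\int_{\partial\Omega}\nu\cdot u_*\,d\sigma=0$. Then \eqref{NS} has a solution with $u|_{\partial\Omega}=u_*$ and $\nabla u\in L^2(\Omega)$ that satisfies \eqref{HKexp}. If $f=0$ and $u_*=ax^\perp$, every such solution obeys
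\begin{equation}\label{energy}
aM=\frac12\int_\Omega|\nabla u+(\nabla u)^\top|^2\,dx>0,
\end{equation}
so that $|x||u(x)|$ tends to a positive limit.
\end{thm}

The construction in Theorem \ref{exist} is Leray's. What is new is that the condition at infinity survives the passage to the limit. We do not claim uniqueness, and the constants in our remainders depend on the solution, whereas \cite{HMN,HK} track their dependence on $a$ for small data. Also, the perturbative results \cite{HMN,GHM} admit some forces that do not satisfy \eqref{force}.

Our proof does not use a fundamental solution. If $u=o(|x|)$, then far from the body the relative velocity $u-ax^\perp$ is, apart from the flux carrier, tangent to closed curves that are nearly circles. We use the label of these curves as a coordinate, as in the von Mises transformation of boundary layer theory. The entire convective term then becomes a drift that does not depend on the angle, and the nonlinearity survives only as a perturbation of the diffusion matrix that vanishes at infinity. This is why no smallness is needed.

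The mechanism is that of the Prandtl--Batchelor theorem \cite{Ba}: fast transport along closed streamlines makes the vorticity nearly constant on them. Functions constant along a large drift are also used in \cite{KZ}, to bound the vorticity in a disc. The use of the imaginary part of the energy identity for each angular mode appears in \cite{GHM}. The complex notation and the formula for circular means in Section \ref{sec:exist} go back to \cite{GW}.

Section \ref{sec:linear} contains two linear lemmas. In Section \ref{sec:vort} we introduce the coordinates and estimate the vorticity. Theorems \ref{main} and \ref{higher} are proved in Section \ref{sec:main}, and Theorem \ref{exist} in Section \ref{sec:exist}.

\section{Linear problems}\label{sec:linear}

We use polar coordinates $(r,\theta)$, with $\theta\in\T:=\R/2\pi\mathbb Z$, and write $\nabla^\perp:=(-\partial_2,\partial_1)^\top$ and $\curl v:=\partial_1v_2-\partial_2v_1$. The mean of $F$ over the circle of radius $r$ is $\avg F(r)$. For scalar $F$ we put $F^\sharp:=F-\avg F$. Unlabelled norms are $L^2$-norms.

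\subsection{A model system on the cylinder}

For $k\in\R$ and a function $\zeta(s,\theta)$ on $\R\times\T$, put $D\zeta:=(\partial_s\zeta-k\zeta,\ \partial_\theta\zeta)^\top$.

\begin{lem}\label{model}
Let $a\ne0$, $k\in\R$ and $0<\lambda<\sqrt{|a|/2}$. Let $h$ be a continuous real function with $h(s)=-ae^{2s}(1+o(1))$ as $s\to\infty$. There are $S,C>0$ with the following property. Let $m=m(s)\geq0$ be Lipschitz with compact support in $(S,\infty)$, and put
\[
b_m:=(|m'|-\lambda e^sm)_+ .
\]
If $\zeta,\Pi\in H^1$ and $G\in L^2$ satisfy
\begin{equation}\label{modeleq}
\partial_s\zeta-k\zeta-\partial_\theta\Pi=G_1,\qquad \partial_\theta\zeta-h(s)\zeta+\partial_s\Pi=G_2
\end{equation}
in a neighborhood of $(\operatorname{supp}m)\times\T$, then
\[
\|mD\zeta\|\le C\big(\|mG\|+\|b_m\zeta\|\big).
\]
\end{lem}

\begin{proof}
By Parseval's identity it suffices to prove the estimate for each Fourier coefficient $\zeta_n(s)$, with a constant independent of $n$. For $n=0$ it is immediate, because $\zeta_0'-k\zeta_0=G_{1,0}$.

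Let $n\neq0$. Multiply the $n$-th coefficients of the two equations by $(m^2\overline{\zeta_n})'$ and $-inm^2\overline{\zeta_n}$, respectively. Then add and integrate in $s$. The terms with $\Pi_n$ form a total derivative and drop out. Put $v:=m\zeta_n$ and $y:=m'\zeta_n$, so that $m\zeta_n'=v'-y$ and $(m^2\overline{\zeta_n})'=m(\bar v'+\bar y)$. We obtain
\[
\int|v'|^2-|y|^2+2i\im(v'\bar y)+(n^2+inh)|v|^2
=\int(kv+mG_{1,n})(\bar v'+\bar y)-in\,mG_{2,n}\bar v .
\]
Fix $a'\in(2\lambda^2,|a|)$, and take $S$ so large that $|h|\ge a'e^{2s}$ for $s>S$. Then $nh$ has constant sign there. Adding to the real part of the identity its imaginary part multiplied by this sign, we find
\[
\int|v'|^2+(n^2+a'e^{2s})|v|^2-|y|^2-2|v'||y|
\le2\int\big(|k||v|+m|G_n|\big)\big(|v'|+|y|+|n||v|\big).
\]
Set $X:=\|v'\|$, $Y:=\|e^sv\|$, $Z:=\|nv\|$ and $\beta:=\|b_m\zeta_n\|$. Since $\|y\|\le\lambda Y+\beta$ and $\|v\|\le e^{-S}Y$,
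\[
X^2-2\lambda XY+(a'-\lambda^2)Y^2+Z^2\le C\big(e^{-S}Y+\|mG_n\|+\beta\big)(X+Y+Z+\beta),
\]
with $C$ independent of $S$ and $n$. The form on the left is positive definite because $a'>2\lambda^2$. For $S$ large we conclude that $X+Y+Z\le C(\|mG_n\|+\beta)$. This proves the claim, since $m(\zeta_n'-k\zeta_n)=v'-y-kv$ and $\|mn\zeta_n\|=Z$.
\end{proof}

\subsection{The Cauchy--Riemann system}

The following standard consequence of the Cauchy formula recovers a velocity field from its vorticity.

\begin{lem}\label{cauchy}
Let $\mu>0$ be a non-integer. Let $v\in H^2_{loc}$ be solenoidal in the exterior of a disc, and suppose that
\[
R^{-2}\|v\|_{L^1(A_R)}=o(R),\qquad\|\curl v\|_{L^4(A_R)}=O(R^{1/2-\mu}).
\]
Then there are $c_j\in\mathbb C$ such that
\[
v_1-iv_2=\sum_{0\le j<\mu-1}c_jz^{-j}+O(|z|^{1-\mu}).
\]
If $\mu>2$, then $c_1=\lim_{r\to\infty}r\avg{v_r-iv_\theta}$.
\end{lem}

\begin{proof}
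The function $W:=v_1-iv_2$ satisfies $\partial_{\bar z}W=F:=-\frac i2\curl v$. Let $N:=\lfloor\mu\rfloor-1$, so that $1<\mu-N<2$. For a fixed large $R_1$ put
\[
V(z):=\frac1\pi\int_{|y|>R_1}\frac{y^NF(y)}{z-y}\,dy_1dy_2,\qquad y=y_1+iy_2 .
\]
We have $\|y^NF\|_{L^1(A_R)}\le CR^{2+N-\mu}$. Summing over dyadic annuli, we see that the regions $|y|<|z|/2$ and $|y|>2|z|$ contribute $O(|z|^{1+N-\mu})$. By H\"older's inequality with exponents $4$ and $4/3$, so does the remaining region.

Hence $z^{-N}V=O(|z|^{1-\mu})$, and $W-z^{-N}V$ is holomorphic for $|z|>R_1$. The mean of its modulus over $A_R$ is $o(R)$, so its Laurent series contains no positive powers. This gives the expansion. The last assertion follows from $zW=r(v_r-iv_\theta)$.
\end{proof}

\section{The vorticity}\label{sec:vort}

In this section $\{u,p\}$ is a solution to \eqref{NS}, and \eqref{force} holds with some $\delta>0$. Interior regularity for the Stokes system gives $u\in H^2_{loc}(\Omega)$ and $p\in H^1_{loc}(\Omega)$. In particular, $u$ is continuous. Put
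\[
\omega:=\curl u,\qquad w:=u-ax^\perp,\qquad\Pi:=p+\tfrac12|u|^2-ax^\perp\cdot u .
\]
We have the identities
\[
\Delta u=\nabla^\perp\omega,\qquad u\cdot\nabla u=\tfrac12\nabla|u|^2+\omega u^\perp,\qquad x^\perp\cdot\nabla u-u^\perp=\nabla(x^\perp\cdot u)+\omega(x^\perp)^\perp .
\]
After rotation by a right angle, the momentum equation therefore reads
\begin{equation}\label{first}
\nabla\omega-\omega w+\nabla^\perp\Pi=f^\perp .
\end{equation}
Consequently, for every $\phi\in H^1$ with compact support in $\Omega$,
\begin{equation}\label{weak}
\int(\nabla\omega-\omega w-f^\perp)\cdot\nabla\phi\,dx=0 .
\end{equation}

\subsection{Flows with finite Dirichlet integral}

For any $v$ with $\nabla v\in L^2(\Omega)$ and large $r_1<r_2$, the Schwarz inequality gives
\begin{equation}\label{log}
|\avg v(r_2)-\avg v(r_1)|\le\|\nabla v\|\sqrt{\log(r_2/r_1)} .
\end{equation}
Together with the Poincar\'e--Sobolev inequality on $A_R$, this yields
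\begin{equation}\label{log2}
\|v\|_{L^q(A_R)}\le CR^{2/q}\sqrt{\log R}\qquad(1\le q<\infty)
\end{equation}
for large $R$. If $v$ vanishes on $\partial\Omega$, one can take $C=C(q,\Omega)\|\nabla v\|$.

\begin{lem}\label{Dsol}
If $\nabla u\in L^2(\Omega)$, then $u(x)=O(|x|^{1/2})$.
\end{lem}

\begin{proof}
Let $\varphi$ be a radial cut-off function, equal to $1$ on $A_R$ and supported in $\{R/2<r<4R\}$, with $|\nabla\varphi|\le C/R$. Take $\phi=\varphi^2\omega$ in \eqref{weak}. Since $x^\perp\cdot\nabla\varphi=0$, we get
\[
\|\nabla(\varphi\omega)\|^2=\|\omega\nabla\varphi\|^2+\int\varphi\omega^2\,u\cdot\nabla\varphi\,dx+\int f^\perp\cdot\nabla(\varphi^2\omega)\,dx .
\]
Put $J:=\|\nabla(\varphi\omega)\|$. As $\omega\in L^2(\Omega)$, Ladyzhenskaya's inequality gives $\|\varphi\omega\|_{L^4}\le CJ^{1/2}$. By \eqref{log2} with $q=4$,
\[
J^2\le C+CR^{-1/2}\sqrt{\log R}\,J^{1/2}+CJ .
\]
Thus $J$, and hence $\|\omega\|_{L^4(A_R)}$, is bounded uniformly in $R$. Now apply Lemma \ref{cauchy} with $\mu=1/2$.
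\end{proof}

Both alternatives in \eqref{class} thus imply $u=o(|x|)$. We assume this for the rest of the section.

\subsection{Streamline coordinates}

For large $r$ we can write $u=kx/r^2+\nabla^\perp\psi$ with a single-valued $\psi\in C^1$. Put
\[
\Gamma(r):=r\avg{u_\theta},\qquad u^\flat:=\frac{kx+\Gamma(r)x^\perp}{r^2},\qquad u^\sharp:=u-u^\flat=\nabla^\perp\psi^\sharp .
\]
Then $\Gamma=o(r^2)$, $\Gamma'=r\avg\omega$ and $\curl u^\sharp=\omega^\sharp$. The polar components of $u^\sharp$ have zero mean on circles. Let $t:=\log r$, and define
\[
\eta(t):=\max_{|x|=e^t}\frac{|u^\sharp(x)|}{|x|},\qquad\Psi:=\psi-\frac a2e^{2t},\qquad H(t):=\avg\Psi(e^t),\qquad h:=H' .
\]
We have
\[
\eta(t)\to0,\qquad |\psi^\sharp|+|\nabla_{t,\theta}\psi^\sharp|\le Ce^{2t}\eta(t),\qquad h(t)=\Gamma(e^t)-ae^{2t}=-ae^{2t}(1+o(1)).
\]
In particular, $H$ is eventually strictly monotone and $H(t)\sim-\frac a2e^{2t}$. For large $t$ we may therefore define a $C^1$-function $s=s(t,\theta)$ by
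\[
H(s)=\Psi(t,\theta)=H(t)+\psi^\sharp(t,\theta).
\]
Since $H(s)/H(t)\to1$, we have $s-t\to0$. The mean value theorem and differentiation then give
\begin{equation}\label{coord}
|s-t|\le C\eta(t),\qquad s_t=\frac{h(t)+\partial_t\psi^\sharp}{h(s)},\qquad s_\theta=\frac{\partial_\theta\psi^\sharp}{h(s)} .
\end{equation}
Hence the Jacobian matrix
\[
P:=\begin{pmatrix}s_t&s_\theta\\0&1\end{pmatrix}
\]
tends to $I$ uniformly in $\theta$. It follows that $(s,\theta)$ are $C^1$-coordinates near infinity, whose range contains a half-cylinder.

Multiplied by $r$ and written in polar components, \eqref{first} becomes
\[
\nabla_{t,\theta}\omega-\omega\binom{k-\partial_\theta\Psi}{\partial_t\Psi}+\nabla_{t,\theta}^\perp\Pi=r\binom{-f_\theta}{f_r}.
\]
We multiply this by $P/\det P$ and use $\nabla_{t,\theta}=P^\top\nabla_{s,\theta}$ and $\nabla_{t,\theta}\Psi=h(s)(s_t,s_\theta)^\top$. The result is
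\begin{equation}\label{cyl}
(I+E)\nabla_{s,\theta}\omega-\omega\binom{k}{h(s)}+\nabla_{s,\theta}^\perp\Pi=g,\qquad E:=\frac{PP^\top}{\det P}-I,\qquad|g|\le Cr|f| .
\end{equation}
Note that $E\to0$ uniformly as $s\to\infty$.

Until the end of this section, $D\omega$ and all norms refer to the variables $(s,\theta)$. We write $\|F\|_j$ for the $L^2$-norm over $(j,j+1)\times\T$, and
\[
F\in X_\mu\quad\text{if}\quad\|F\|_j=O(e^{-\mu j})\ \text{ as }j\to\infty .
\]
Because $s-t\to0$ and $\det P\to1$, the class $X_\mu$ and the property $\|F\|_j\to0$ are unchanged if the norms are computed in $(t,\theta)$. Assumption \eqref{force} gives $g\in X_{2+\delta}$.

Equation \eqref{cyl} has the form \eqref{modeleq} with
\[
\zeta=\omega,\qquad G=g-E\,D\omega-k\omega Ee_1,\qquad e_1:=(1,0)^\top .
\]
Fix $\lambda\in(0,\sqrt{|a|/2})$ and apply Lemma \ref{model}. If $S$ is a sufficiently large integer, the term $E\,D\omega$ can be absorbed on the left. We arrive at the basic estimate
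\begin{equation}\label{key}
\|mD\omega\|\le C\big(\|mg\|+|k|\,\|m|E|\omega\|+\|b_m\omega\|\big),
\end{equation}
valid for all Lipschitz $m(s)\ge0$ with compact support in $(S,\infty)$. We are free to increase $S$.

\subsection{Decay estimates}

\begin{lem}\label{zero}
We have $\|\omega\|_j+\|\nabla_{s,\theta}\omega\|_j\to0$ as $j\to\infty$. Moreover, $\avg\omega(r)\to0$ and
\begin{equation}\label{Eeta}
|P-I|+|E|\le C\eta(t).
\end{equation}
\end{lem}

\begin{proof}
Let $\varphi:=\varphi_0(s-j)$, where $\varphi_0\in C_0^\infty(-1,2)$, $0\le\varphi_0\le1$ and $\varphi_0=1$ on $[0,1]$. For $m=\varphi^2$ we have $b_m\le C\varphi$, so \eqref{key} gives
\[
\|\varphi^2\nabla_{s,\theta}\omega\|\le C\|\varphi\omega\|+o(1)\qquad(j\to\infty).
\]
On the other hand, $\Delta_{t,\theta}\psi=e^{2t}\omega$ and $|\nabla_{t,\theta}\psi|=o(e^{2t})$. Therefore
\[
\int\varphi^2\omega^2\,dt\,d\theta=-\int\nabla_{t,\theta}\psi\cdot\nabla_{t,\theta}\big(e^{-2t}\varphi^2\omega\big)\,dt\,d\theta
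\le o(1)\big(\|\varphi^2\nabla_{s,\theta}\omega\|+\|\varphi\omega\|\big).
\]
Together these inequalities give $\|\varphi\omega\|^2\le o(1)(\|\varphi\omega\|+1)$, and the first assertion follows.

The one-dimensional Sobolev inequality in $t$ now shows that $\avg\omega\to0$. Hence $h'(t)=e^{2t}(\avg\omega-2a)=O(e^{2t})$, and $|h(t)-h(s)|\le Ce^{2t}\eta(t)$. Inserting this in \eqref{coord} gives \eqref{Eeta}.
\end{proof}

Next, let $\ell(s)$ be Lipschitz and bounded from above on $(S,\infty)$, with $|\ell'|\le\lambda e^s$. Take $m=\chi e^\ell$ in \eqref{key}, where the cut-off function $\chi(s)$ equals $1$ on $[S+1,L]$, is supported in $(S,L+1)$, and satisfies $|\chi'|\le2$. Then $b_m\le|\chi'|e^\ell$. By Lemma \ref{zero}, the contribution of $(L,L+1)$ to $\|b_m\omega\|$ vanishes as $L\to\infty$. Thus
\begin{equation}\label{weighted}
\|e^\ell D\omega\|_{L^2(s>S+1)}\le C\big\|e^\ell\big(|g|+|k||E||\omega|\big)\big\|_{L^2(s>S)}+C\|e^\ell\omega\|_S ,
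\end{equation}
with $C$ independent of $\ell$.

Put $\kappa:=3+\delta$, and increase $S$ so that $\lambda e^S\ge\kappa$. The choice $\ell=-\kappa|s-j|$ gives, for $j\ge S+1$,
\begin{equation}\label{discrete}
\|D\omega\|_j\le Ce^{-(2+\delta)j}+C|k|\sum_{i\ge S}e^{-\kappa|i-j|}\varepsilon_i\|\omega\|_i,\qquad\varepsilon_i:=\sup_{i<s<i+1}|E|\to0 .
\end{equation}

\begin{lem}\label{power}
If $k=0$, then $\omega,\nabla_{s,\theta}\omega\in X_{2+\delta}$. For every $k$ there is an irrational $\alpha\in(0,1)$ such that $\omega\in X_\alpha$.
\end{lem}

\begin{proof}
Put $W_j:=\|\omega\|_j$. From
\[
\omega(s+1,\theta)-e^k\omega(s,\theta)=\int_s^{s+1}e^{k(s+1-\tau)}(D\omega)_1(\tau,\theta)\,d\tau
\]
we obtain
\begin{equation}\label{step}
|W_{j+1}-e^kW_j|\le C\big(\|D\omega\|_j+\|D\omega\|_{j+1}\big).
\end{equation}
If $k=0$, then \eqref{discrete} says that $\nabla_{s,\theta}\omega\in X_{2+\delta}$. Summing \eqref{step} from $j$ to infinity and using $W_j\to0$, we get $\omega\in X_{2+\delta}$.

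Let $k\neq0$. We use \eqref{step} with index $j$ if $k>0$, and with index $j-1$ if $k<0$. In both cases
\[
W_j\le e^{-|k|}\max\{W_{j-1},W_{j+1}\}+C\sum_{|l-j|\le1}\|D\omega\|_l .
\]
Fix an irrational $\alpha$ with $0<\alpha<\min\{|k|,1\}$. For $N\in\mathbb N$ put
\[
q_j:=e^{\alpha\min\{j,N\}},\qquad K_N:=\sup_{j\ge S}q_jW_j<\infty .
\]
Since $q_j\le e^{\alpha|i-j|}q_i$, estimate \eqref{discrete} yields, for $j\ge S+2$,
\[
q_jW_j\le\Big(e^{\alpha-|k|}+C\sum_{i\ge S}e^{-(\kappa-\alpha)|i-j|}\varepsilon_i\Big)K_N+C,
\]
with $C$ independent of $N$. The sum tends to zero as $j\to\infty$. Hence there are $j_0$ and $\vartheta<1$, both independent of $N$, such that $q_jW_j\le\vartheta K_N+C$ for $j\ge j_0$. It follows that
\[
K_N\le\frac C{1-\vartheta}+\max_{S\le j\le j_0}e^{\alpha j}W_j .
\]
Letting $N\to\infty$ gives $\omega\in X_\alpha$.
\end{proof}

When $k<0$, the vorticity of a Hamel flow may decay arbitrarily slowly. Its non-radial part vanishes, however, and the next lemma exploits this.

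\begin{lem}\label{gain}
Suppose that $u^\sharp=O(|x|^{1-\mu})$ for some $\mu\ge0$, and let $\mu_1:=\min\{\mu+\alpha,2+\delta\}$. Then
\[
\|\omega^\sharp\|_{L^4(A_R)}=O(R^{1/2-\mu_1}).
\]
\end{lem}

\begin{proof}
By \eqref{Eeta}, $|P-I|+|E|=O(e^{-\mu s})$. Lemma \ref{power} and \eqref{discrete} give $D\omega\in X_{\mu_1}$, because $\kappa>\mu_1$. Returning to the variables $(t,\theta)$, we have
\[
\nabla_{t,\theta}\omega-k\omega e_1=P^\top D\omega+k\omega(P^\top-I)e_1\in X_{\mu_1}.
\]
The second component and Poincar\'e's inequality on $\T$ show that $\partial_\theta\omega^\sharp,\omega^\sharp\in X_{\mu_1}$. The first component then gives
\[
\partial_t\omega^\sharp=k\omega^\sharp+(\partial_t\omega-k\omega)^\sharp\in X_{\mu_1}.
\]
The claim follows from the embedding $H^1\subset L^4$ on pieces of the cylinder of unit length, together with $dx=e^{2t}dt\,d\theta$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{higher}}\label{sec:main}

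\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{Dsol} we may assume that $u=o(|x|)$.

\emph{Step 1: the non-radial part.} We apply Lemma \ref{gain}, and then Lemma \ref{cauchy} with $v=u^\sharp$, successively for $\mu=0,\alpha,2\alpha,\dots$. The exponent $\mu_1$ is never an integer. As long as $\mu_1<1$, the conclusion is $u^\sharp=O(|x|^{1-\mu_1})$, which is the hypothesis of the next round. In the first round with $\mu_1>1$ we obtain
\begin{equation}\label{limit}
u^\sharp(x)\to u_\infty\qquad\text{as }|x|\to\infty
\end{equation}
for some $u_\infty\in\R^2$. The Cartesian components of $u^\flat$ have zero mean on circles, so $\avg u\to u_\infty$.

If $u_\infty=0$, the iteration can be continued. In each further round the coefficient $c_0$ of Lemma \ref{cauchy} vanishes by \eqref{limit}. When $\mu_1>2$, the coefficient $c_1$ vanishes too, since $\avg{u_r^\sharp}=\avg{u_\theta^\sharp}=0$. No other coefficient occurs, because $2+\delta<3$. After finitely many rounds $\mu_1=2+\delta$, and
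\begin{equation}\label{sharp}
u^\sharp(x)=O(|x|^{-1-\delta}).
\end{equation}

\emph{Step 2: the shift.} For general $u_\infty$, the flow \eqref{shift} again satisfies \eqref{force} and $\widetilde u=o(|x|)$. By Lemma \ref{zero},
\[
|\nabla u^\flat|\le C\big(r^{-2}(|k|+|\Gamma|)+|\avg\omega|\big)\to0 .
\]
Together with \eqref{limit}, this gives
\[
\widetilde u(x)-u^\flat(x)=u^\flat(x+x_0)-u^\flat(x)+u^\sharp(x+x_0)-u_\infty\to0 .
\]
Hence $\avg{\widetilde u}\to0$. Replacing $u$ by $\widetilde u$, we may assume from now on that $u_\infty=0$, so that \eqref{sharp} holds.

\emph{Step 3: the radial part.} Let $\Sigma:=T(u,p)-u\otimes w$. This is the tensor in \eqref{torque}, and \eqref{NS} reads
\begin{equation}\label{stress}
\Div\Sigma=au^\perp-f .
\end{equation}
Since $T$ is symmetric,
\[
\Sigma:\nabla x^\perp=-u\cdot w^\perp=-a\,x\cdot u=-x^\perp\cdot au^\perp .
\]
Therefore $\Div(\Sigma^\top x^\perp)=-x^\perp\cdot f$. Integrating over $\Omega\cap\{|x|<r\}$ and using \eqref{force}, we find
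\[
2\pi r^2\avg{T_{r\theta}-u_ru_\theta}=-M+\int_{|y|>r}y^\perp\cdot f\,dy=-M+O(r^{-\delta}).
\]
Here $T_{r\theta}=r\partial_r(u_\theta/r)+r^{-1}\partial_\theta u_r$, so that $r^2\avg{T_{r\theta}}=r\Gamma'-2\Gamma$. Moreover, by \eqref{sharp},
\[
r^2\avg{u_ru_\theta}=k\Gamma+r^2\avg{u_r^\sharp u_\theta^\sharp}=k\Gamma+O(r^{-2\delta}).
\]
We conclude that
\[
r\Gamma'-(2+k)\Gamma=-\frac M{2\pi}+O(r^{-\delta}).
\]
The function $\Gamma_0$ from \eqref{hamel} solves this equation without the error term. Hence
\[
\big(r^{-2-k}(\Gamma-\Gamma_0)\big)'=O(r^{-3-k-\delta}).
\]
If $k>-2-\delta$, the right-hand side is integrable at infinity, and $\Gamma=\Gamma_0+cr^{2+k}+O(r^{-\delta})$ for some $c\in\R$. For $k\ge0$ the bound $\Gamma=o(r^2)$ forces $c=0$. If $k\le-2-\delta$, integration from a fixed radius gives $\Gamma=\Gamma_0+O(r^{-\delta})$, with an additional factor $\log r$ when $k=-2-\delta$.

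Combined with \eqref{sharp}, this is \eqref{structure}. For $k=0$, replacing $x-x_0$ by $x$ changes the profile by $O(|x|^{-2})$, which gives \eqref{structure0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
Again $u=o(|x|)$ by Lemma \ref{Dsol}. Lemma \ref{power} and the Sobolev embedding give $\|\omega\|_{L^4(A_R)}=O(R^{1/2-(2+\delta)})$. Assertion (i) is then Lemma \ref{cauchy} with $v=u$ and $\mu=2+\delta$.

For (ii), fix $\lambda\in(0,\sqrt{|a|/2})$ and take $S$ so large that $g=0$ for $s>S$. Use \eqref{weighted} with $\ell=\lambda e^{\min\{s,N\}}$. Its right-hand side is bounded independently of $N$, so
\[
\exp(\lambda e^s)\nabla_{s,\theta}\omega\in L^2\big((S+1,\infty)\times\T\big).
\]
Since $\|\omega\|_j\to0$, integration from $s$ to infinity gives $\|\omega(s,\cdot)\|_{L^2(\T)}\le C\exp(-\lambda e^s)$. As $e^s/r\to1$, it follows that $e^{\lambda'|x|}\omega$ is square integrable near infinity for every $\lambda'<\lambda$.

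For large $|x|$ we have $-\Delta\omega+w\cdot\nabla\omega=0$ and $|w|\le C|x|$. On the disc $B$ with center $x$ and radius $1/|x|$, the drift is bounded after rescaling to the unit disc. Interior elliptic estimates therefore give
\[
|\omega(x)|+|x|^{-1}|\nabla\omega(x)|\le C|x|\,\|\omega\|_{L^2(B)} .
\]
Since $\lambda'<\lambda<\sqrt{|a|/2}$ were arbitrary, (ii) follows.
\end{proof}

\section{Proof of Theorem \ref{exist}}\label{sec:exist}

\begin{proof}
\emph{Step 1: Leray's construction.} The boundary is connected and $u_*$ has zero flux. By the Leray--Hopf extension lemma \cite[Sections IX.4 and X.4]{G}, there is a solenoidal $V\in H^1(\Omega)$ with bounded support and trace $u_*$ such that
\[
\Big|\int_\Omega(v\cdot\nabla v)\cdot V\,dx\Big|\le\frac12\|\nabla v\|^2
\]
for all solenoidal $v\in H^1_0(\Omega)$ with bounded support.

For large $\rho$ we seek a weak solution $u_\rho=V+v$ of \eqref{NS} in $\Omega_\rho:=\Omega\cap\{|x|<\rho\}$, with solenoidal $v\in H^1_0(\Omega_\rho)$. Test the equation with $v$. We have
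\[
\int\big((u_\rho-ax^\perp)\cdot\nabla v+av^\perp\big)\cdot v\,dx=0,
\]
and the term $\int(v\cdot\nabla V)\cdot v\,dx$ is controlled by the choice of $V$. The remaining terms, other than $\|\nabla v\|^2$, are linear in $v$. They are bounded by $C\|\nabla v\|$ with $C$ independent of $\rho$, by Poincar\'e's inequality on a fixed bounded part of $\Omega$ and by \eqref{force} and \eqref{log2}.

The Galerkin method thus provides solutions with $\|\nabla u_\rho\|\le C$. We extend them by zero. Along a sequence $\rho\to\infty$ they converge, weakly in $H^1_{loc}(\overline\Omega)$ and strongly in $L^4_{loc}(\overline\Omega)$, to a field $u$ with $\nabla u\in L^2(\Omega)$ and $u|_{\partial\Omega}=u_*$. With the associated pressure, $u$ is a solution to \eqref{NS}. By Theorem \ref{main} it satisfies \eqref{structure0}, and we must show that $u_\infty=0$.

\emph{Step 2: the limit at infinity.} Let $\omega_\rho:=\curl u_\rho$ and $W_\rho:=u_{\rho,1}-iu_{\rho,2}$. The equation $2\partial_{\bar z}W_\rho=-i\omega_\rho$ reads $(\partial_r+ir^{-1}\partial_\theta)W_\rho=-ie^{-i\theta}\omega_\rho$. Hence
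\[
\frac d{dr}\avg{W_\rho}=-i\avg{e^{-i\theta}\omega_\rho}.
\]
Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $R$ and $\rho\gg R$ put
\[
\chi(r):=\chi_0\Big(\frac rR\Big)\chi_0\Big(\frac{\rho-r}{\sqrt\rho}\Big),\qquad\phi:=\frac{\chi(r)}z .
\]
Identity \eqref{weak} holds for $u_\rho$ in $\Omega_\rho$, and we apply it to this $\phi$. Since $x^\perp\cdot\nabla\phi=-i\phi$, the rotational term is
\[
a\int\omega_\rho\,x^\perp\cdot\nabla\phi\,dx=2\pi a\int\chi\,\frac d{dr}\avg{W_\rho}\,dr=-2\pi a\int\chi'\avg{W_\rho}\,dr .
\]
Integrating the viscous term by parts, we obtain
\begin{equation}\label{means}
2\pi|a|\,\Big|\int\chi'\avg{W_\rho}\,dr\Big|\le\|\omega_\rho\|\big(\|\Delta\phi\|+\||u_\rho||\nabla\phi|\|\big)+\|f\|_{L^2(r>R)}\|\nabla\phi\| .
\end{equation}

Let $\Lambda:=\{\rho-2\sqrt\rho<r<\rho-\sqrt\rho\}$, a layer of area $O(\rho^{3/2})$. Because $1/z$ is harmonic,
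\[
|\Delta\phi|\le CR^{-3}\mathbf 1_{A_R}+C\rho^{-2}\mathbf 1_\Lambda,\qquad|\nabla\phi|\le Cr^{-2}\mathbf 1_{\{r>R\}}+C\rho^{-3/2}\mathbf 1_\Lambda .
\]
Estimate \eqref{log2} holds for $u_\rho$ uniformly in $\rho$. Using it with $q=2$, we see that the right-hand side of \eqref{means} is at most
\[
CR^{-1}\sqrt{\log R}+C\rho^{-1/2}\sqrt{\log\rho}.
\]
Moreover, $\avg{W_\rho}(\rho)=0$, so \eqref{log} gives $|\avg{W_\rho}|\le C\rho^{-1/4}$ in $\Lambda$. The layer $\Lambda$ therefore contributes $O(\rho^{-1/4})$ to the left-hand side of \eqref{means}. Letting $\rho\to\infty$ along the sequence, we find
\[
\Big|\int_R^{2R}\frac1R\chi_0'\Big(\frac rR\Big)\avg u(r)\,dr\Big|\le CR^{-1}\sqrt{\log R}.
\]
The integral tends to $u_\infty$ as $R\to\infty$. Hence $u_\infty=0$, and \eqref{HKexp} follows.

\emph{Step 3: the torque.} Let $f=0$ and $u_*=ax^\perp$, and let $u$ be any solution with $\nabla u\in L^2(\Omega)$ and \eqref{HKexp}. By \eqref{first} and Theorem \ref{higher}(ii), $\nabla\Pi$ decays exponentially, so $\Pi$ has a limit at infinity. Since $x^\perp\cdot u\to M/4\pi$, the pressure also has a limit $p_\infty$.

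Multiply \eqref{stress} by $\varphi u$, where $\varphi:=1-\chi_0(r/R)$, and integrate by parts. On $\partial\Omega$ we have $u=ax^\perp$ and $w=0$, and $\int u\cdot\nabla\varphi\,dx=0$ because the flux vanishes. We obtain
\[
aM=\frac12\int_\Omega\varphi\,|\nabla u+(\nabla u)^\top|^2\,dx+\int_{A_R}\Big(T(u,p-p_\infty)u-\frac12|u|^2u\Big)\cdot\nabla\varphi\,dx .
\]
As $|u||\nabla\varphi|\le CR^{-2}$ on $A_R$, the last integral tends to zero when $R\to\infty$. This proves the identity in \eqref{energy}. If its right-hand side vanished, $u$ would be a rigid motion that decays at infinity, and hence zero. This contradicts the boundary condition.
\end{proof}

\end{document}
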